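# A Hamilton-Jacobi approach to the linear conjecture for structured populations in random environments

Claude

*Autonomous unpublished manuscript*

**Abstract.** The linear conjecture of van den Bosch, Metz and Diekmann asserts that a population with no Allee effect and with local interactions invades at the velocity of its linearization. We prove it for renewal models with general age, stage or trait structure, in any dimension, under uniform moment and irreducibility conditions. The environment is stationary and ergodic in space and time, with no mixing assumption. The density dependence need not be monotone and may have infinite memory. When the memory is short, the Hopf-Cole transform of the solution converges to the Hopf-Lax solution of a Hamilton-Jacobi equation with obstacle. The difficulties are that the model has no comparison principle and that the linear problem has, in general, no principal eigenfunction.

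**AMS Class. No:** 92D25, 92D30, 35F21, 35B27, 60K37.

## 1 Introduction

Invasion speeds in ecology are usually computed from a linear model. The justification is the *linear conjecture* [BMD, M]. It predicts that the nonlinear model has the same velocity as its linearization, provided that

(a) individuals never do better in an occupied environment than in a virgin one, and

(b) an individual has a negligible influence on the environment far from itself.

This is meant to hold for any life history and any form of density dependence. Can it be proved at that level of generality?

The classical proofs concern order-preserving models, or models that lie between two such models [D, T, W, Lu, TZ, LLW]. See [GHR] for recent results in periodic media. Without an order, the conjecture is known for particular parabolic equations and systems. These include the non-local Fisher-KPP equation [HR], prey-predator systems [DGM], and non-cooperative KPP systems in homogeneous or periodic media [G1, G2].

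In random media, the results we know of concern scalar equations with a comparison principle [GF, LS]. When the coefficients are also random in time, these results assume a constant diffusion matrix [KV, NX] or decaying temporal correlations [Z]. Yet the conjecture is routinely applied to non-monotone stage-structured models [NC], including in random environments [SR, ElS]. We know of no proof that covers such models in general.

Our starting point is the work of Bouin and Mirrahimi [BM] on a non-local equation structured by space and trait. It builds on [EvS]; see [LWY] for a recent account of the Hamilton-Jacobi method. Their idea has two parts. After a Hopf-Cole transformation the trait disappears, and it survives only through an effective Hamiltonian of the linear problem. The competition term then matters only where the limiting phase vanishes, so it never has to be compared between two solutions. We show that this idea requires neither a differential equation nor an eigenfunction.

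**The model.** Time runs over $\mathbb T=\mathbb R$ or $\mathbb Z$. An individual is labelled by $z=(t,x,\theta)$: its time of birth, its place of birth $x\in\mathbb R^d$, and its state at birth $\theta$, which belongs to a probability space $(\Theta,\nu)$. Let $m=dt\,dx\,\nu(d\theta)$, where $dt$ is the counting measure if $\mathbb T=\mathbb Z$. For $y=(n,j)\in\mathbb Z^{1+d}$, define the *cell*
$$\Lambda_y=\{n\le t<n+1,\ x\in j+[0,1)^d\},\qquad m(\Lambda_y)=1 .$$

The births form a locally finite measure $b$ which solves the renewal equation $b=b_0+bK^b$, in the sense that
$$b=\sum_{k\ge0}b_0\,(K^b)^k. \tag{1}$$
The founders $b_0\le Cm$ are born during $0\le t<1$. The kernel $K^b(z,dz')$ gives the expected offspring of the individual $z$ in the environment that $b$ itself creates. We prescribe no formula for it. We only compare it with the kernel $K$ of the virgin environment. Both kernels are carried by $\{t'>t\}$, and we set $K^b=K$ for $t<0$.

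The kernel $K=K_\omega$ depends measurably on a random parameter $\omega$. We assume that
$$K_{\tau_y\omega}(z,A)=K_\omega(z+y,A+y)$$
for an ergodic measure-preserving action $(\tau_y)$ of $\mathbb Z^{1+d}$. Homogeneous and periodic environments are special cases.

A *chain* is a sequence $z_0,\dots,z_k$, with $k\ge 0$, weighted by $K(z_0,dz_1)\cdots K(z_{k-1},dz_k)$. The *size* of a step from $z$ to $z'$ is $|t'-t|+|x'-x|$. An *$R$-link* from $\Lambda_y$ to $\Lambda_{y+(n,j)}$ is a chain with at most $Rn$ steps, all of size at most $R$, whose first and last steps last at least one unit of time.

We make two assumptions on the virgin environment, uniformly in $\omega$.

**(H1)** There are $\lambda,\gamma>0$ such that $\int e^{-\lambda(t'-t)+\gamma|x'-x|}K(z,dz')\le\frac12$ for all $z$.

**(H2)** There is an open convex set $V\ni0$, possibly $\mathbb R^d$, such that $K(z,\cdot)$ is carried by $\{x'-x\in(t'-t)\overline V\}$. For each compact $V'\subset V$ there is $R$ with the following property. If $z\in\Lambda_y$, $n\ge R$ and $j\in nV'$, then the endpoints of the $R$-links issued from $z$ define a measure at least $e^{-Rn}m$ on $\Lambda_{y+(n,j)}$.

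Assumption (H2) says that every possible velocity and every state can be realized at an at most exponential cost. It plays the role of the estimate in the trait variable in [BM].

To describe the density dependence, let the *disturbance* $D_R(y)$ be the least $D\in[0,1]$ such that $K^b(z,\cdot)\ge(1-D)K(z,\cdot)$ on steps of size at most $R$, for all $z\in\Lambda_y$. Let $Q=(t,x)+(-q,q)^{1+d}$ be a cube and $2Q$ its double. We use three means:

- $D_{R,\varepsilon}(Q)$, the mean of $D_R(y)$ over $\varepsilon y\in Q$;
- $M_\varepsilon(Q)$, the mean of $b(\Lambda_y)$ over $\varepsilon y\in 2Q$;
- $\overline M_\varepsilon(Q)$, the mean of the cumulative births $\sum_{\varepsilon n<t+2q}b(\Lambda_{(n,j)})$ over $|\varepsilon j-x|_\infty<2q$.

**(H3)** $\sup_yD_R(y)<1$ for every $R$.

**(H4)** For all $R,\eta>0$ there is $\delta>0$ such that, for every cube $Q$ and all small $\varepsilon$, the bound $\overline M_\varepsilon(Q)\le\delta$ implies $D_{R,\varepsilon}(Q)\le\eta$.

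**(H5)** $K^b\le K$.

The conjecture was formulated in words. Here (H5) expresses (a), and (H4) is a weak, averaged form of (b). Assumption (H4) allows permanent effects, such as the depletion of susceptibles. We call **(H4')** the stronger assumption of short memory, in which $M_\varepsilon$ replaces $\overline M_\varepsilon$. Assumption (H3) prevents a population from sterilizing its surroundings completely. Examples are given in Section 7.

The statements involve the linear problem through
$$a(y,y')=\int_{\Lambda_y}m(dz)\sum_{k\ge0}K^k(z,\Lambda_{y'}),\qquad \mathcal C=\{(t,x):t>0,\ x\in tV\}.$$

**Lemma 1 (Effective growth rate).** *Assume (H1), (H2). There is a deterministic, concave, positively homogeneous, upper semicontinuous function $\Phi\le\lambda t-\gamma|x|$, finite on $\mathcal C$ and equal to $-\infty$ outside $\overline{\mathcal C}$, such that almost surely:*

*(i) if $\varepsilon y_\varepsilon\to Y$ and $\varepsilon y'_\varepsilon\to Y'$, then $\limsup\varepsilon\ln a(y_\varepsilon,y'_\varepsilon)\le\Phi(Y'-Y)$;*

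*(ii) if $\varepsilon y_\varepsilon\to Y\in\mathcal C$, then $\varepsilon\ln a(0,y_\varepsilon)\to\Phi(Y)$.*

We set
$$L(v)=\Phi(1,v),\qquad W=\{L\ge0\},\qquad H(p)=\sup_v\,\big(L(v)+p\cdot v\big).$$
The set $W$ is compact and convex. The condition $L(0)>0$ means that the linear population grows at a fixed place. Our main result is the following.

**Theorem 1 (The linear conjecture).** *Assume (H1)–(H4) and $L(0)>0$. Let $b_0\neq0$ have bounded support, and put $\mathcal N_t(A)=b([0,t]\times tA\times\Theta)$. Almost surely:*

*(i) There is $\delta_0>0$, depending only on $K$ and on the constants in (H3) and (H4), such that*
$$\liminf_{t\to\infty}t^{-d}\mathcal N_t(A)\ge\delta_0|A|\qquad\text{for every open }A\subset W .$$

*(ii) If (H5) also holds, then $\mathcal N_t(A)$ tends to $0$ exponentially fast for every closed set $A$ disjoint from $W$.*

Fix $\delta\in(0,\delta_0)$, and consider the union of the unit cubes where at least $\delta$ births have occurred by time $t$. Under (H1)–(H5), this set divided by $t$ converges to $W$ in the Hausdorff distance. The theorem applies to $K^b=K$, so $W$ is the spreading set of the linear model.

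With short memory we can also describe the wake and treat general data. Consider a family $b^\varepsilon$ of solutions, and let
$$u_\varepsilon(t,x)=\varepsilon\ln b^\varepsilon\big(\Lambda_{\lfloor(t,x)/\varepsilon\rfloor}\big).$$
Let $u_0:\mathbb R^d\to[-\infty,0]$ be upper semicontinuous and not identically $-\infty$. We say that the founders have *profile* $u_0$ if two conditions hold:

- whenever $\varepsilon j_\varepsilon\to x$, the supremum $\beta_\varepsilon$ of the density of $b_0^\varepsilon$ on $\Lambda_{(0,j_\varepsilon)}$ satisfies $\limsup\varepsilon\ln\beta_\varepsilon\le u_0(x)$;
- for each $x$, some such sequence satisfies $\varepsilon\ln b_0^\varepsilon(\Lambda_{(0,j_\varepsilon)})\to u_0(x)$.

**Theorem 2 (Asymptotic behavior).** *Assume (H1), and (H2) with $V=\mathbb R^d$. Let $b^\varepsilon$ satisfy (H3), (H4'), (H5), $b_0^\varepsilon\le Cm$ and $b^\varepsilon(\Lambda_y)\le C$, uniformly in $\varepsilon$, with founders of profile $u_0$. Almost surely:*

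*(i) $u_\varepsilon$ converges locally uniformly in $\{t>0\}$ to*
$$u=\min(0,U),\qquad U(t,x)=\max_\xi\,\big[u_0(\xi)+\Phi(t,x-\xi)\big]. \tag{2}$$

*(ii) If $\max L>0$, there is $\delta_0>0$ such that*
$$\liminf_{\varepsilon\to0}\varepsilon^{1+d}\,b^\varepsilon(\varepsilon^{-1}A\times\Theta)\ge\delta_0|A|\qquad\text{for every open }A\subset\{t>0,\ u=0\}.$$

The following heuristic explains these results. Write $b\approx e^{u/\varepsilon}$. Where $u<0$ the environment is almost virgin, so $u$ should solve the effective equation of the linear problem. Saturation forces $u\le0$. This suggests
$$\max\big(\partial_tu-H(-\nabla u),\,u\big)=0,$$
which is the analogue of the limit equation in [BM], and (2) is its Hopf-Lax formula. With infinite memory, the environment is virgin only where $u$ has *always* been negative. The equation then says nothing about the wake, but it still governs the first arrival.

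The theorems do not identify the state behind the front, which depends on the model. Some restrictions on the verbal conjecture are unavoidable. In (H5) we compare kernels rather than total reproduction, because density-dependent dispersal can push a front. Some uniformity in $\theta$ is also needed: when motility is unbounded, competition can hold the front behind its linear prediction [CHMTD].

In [BM], the effective equation is obtained by perturbing test functions with an eigenfunction. We use instead the following estimate, which involves the disturbance only through its average in a tube.

**Theorem 3 (Growth along segments).** *Assume (H1)–(H3). Let $v\in V$ be rational and $\eta>0$. There are constants $R$, $C$, $\rho\in(0,\frac12)$ and $r_0\in(0,\frac\rho4)$ for which the following holds almost surely. Let $Y\in[0,\infty)\times\mathbb R^d$, $s>0$ and $0<r\le r_0$. Let $\mathcal T$ be the closed $2rs$-neighborhood of*
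$$\{Y+\sigma(1,v):\ \rho s\le\sigma\le(1-\rho)s\}.$$
*If $\varepsilon y_\varepsilon\to Y$ and $\varepsilon y'_\varepsilon\to Y+s(1,v)$, then*
$$b(\Lambda_{y'_\varepsilon})\ge b(\Lambda_{y_\varepsilon})\exp\Big\{\frac s\varepsilon\Big[L(v)-\eta-\frac C{r^{d}}\Big(\frac\varepsilon s\Big)^{1+d}\sum_{\varepsilon y\in\mathcal T}D_R(y)-o(1)\Big]\Big\}. \tag{3}$$
*The solution $b$ may depend on $\varepsilon$, provided (H3) holds uniformly.*

Section 2 treats the linear problem and Section 3 proves Theorem 3. Theorems 1 and 2 follow in Sections 4 and 5. Section 6 relates $H$ to the usual formulas for the speed, and Section 7 verifies the assumptions for several models.

## 2 The linear problem (The proof of Lemma 1)

The proof follows the usual scheme for shape theorems in stochastic homogenization; compare [NX, AS]. We use two classical results.

- *Kingman's theorem* [Ki]. Let $T$ preserve the probability. If $|X_k|\le Ck$ and $X_{k+l}\ge X_k+X_l\circ T^k$, then $X_k/k$ converges almost surely. The limit is $T$-invariant and has mean $\lim\mathbb EX_k/k$.
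- *The multiparameter ergodic theorem* [Kr]. If $f$ is bounded and measurable, then almost surely
$$\varepsilon^{1+d}\sum_y\varphi(\varepsilon y)f(\tau_y\omega)\to\mathbb Ef\int\varphi\qquad\text{for all }\varphi\in C_c(\mathbb R^{1+d}). \tag{4}$$

**Step 1. Gluing chains.** Let $y=(n,j)$. If a chain ending in $\Lambda_y$ is continued by a link, the junction is the last term born during $[n,n+1)$. If a link ending in $\Lambda_y$ is continued by any chain, the junction is the first such term. Gluing at prescribed cells is therefore injective. Weights multiply, and no chain is counted twice. The same holds for chains weighted by $K^b$.

Let $\ell$ be an integer that can serve as $R$ in (H2) for $V'=\{0\}$. Set
$$\bar\ell=(\ell,0),\qquad g(y,y')=e^{-\ell^2}a(y,y'-\bar\ell).$$
Inserting an $\ell$-link from $\Lambda_{y'-\bar\ell}$ to $\Lambda_{y'}$ gives
$$g(y,y')\,a(y',y'')\le a(y,y''),\qquad g(y,y')\,g(y',y'')\le g(y,y''). \tag{5}$$
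The weight in (H1) is submultiplicative along chains, so
$$a(y,y+(n,j))\le Ce^{\lambda n-\gamma|j|}. \tag{6}$$
By (H2), for each compact $V'\subset V$,
$$a(y,y+(n,j)),\ g(y,y+(n,j))\ge e^{-Cn}\qquad\text{if } n\ge C,\ j\in nV'. \tag{7}$$

**Step 2. Rational directions.** For $w\in\mathcal C\cap\mathbb Z^{1+d}$, let
$$\Phi(w)=\lim_{k\to\infty}\frac1k\,\mathbb E\ln g(0,kw).$$
The limit exists by (5)–(7). It is homogeneous and superadditive in $w$. It thus extends to a concave, locally bounded function on the rational points of $\mathcal C$, and then to a continuous concave function on $\mathcal C$. We take its upper semicontinuous extension to $\overline{\mathcal C}$ and set $\Phi=-\infty$ elsewhere. The bound $\Phi\le\lambda t-\gamma|x|$ follows from (6).

Replace $w$ by a large multiple, so that $|\ln g(0,kw)|\le Ck$ for all $k\ge1$. By Kingman's theorem, $k^{-1}\ln g(0,kw)$ converges almost surely to a $\tau_w$-invariant variable $Z$ with mean $\Phi(w)$. Given $y$, fix $l$ large and write
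$$g(y,y+kw)\ge g(y,lw)\;g(lw,(k-l)w)\;g((k-l)w,y+kw).$$
By (7), the outer factors are bounded below independently of $k$. Hence $Z\circ\tau_y\ge Z$. Both sides have the same mean, so they are equal. By ergodicity, $Z=\Phi(w)$ almost surely.

**Step 3. The upper bound.** The displacement of any chain lies in the convex cone $\overline{\mathcal C}$. So if $Y'-Y\notin\overline{\mathcal C}$, then $a(y_\varepsilon,y'_\varepsilon)=0$ for small $\varepsilon$.

Otherwise, let $\eta>0$ be small and rational. Choose a rational point $P=w/N\in\mathcal C$ within $\eta^2$ of $Y'-Y+(2\eta,0)$, with $w$ as in Step 2 and $N$ a positive integer. For some $k_0$, the event
$$\mathcal G=\{\ln g(0,kw)\le k(\Phi(w)+\eta)\ \text{ for all }k\ge k_0\}$$
has positive probability. By (4), there are lattice points $\tilde y_\varepsilon$ with $\tau_{\tilde y_\varepsilon}\omega\in\mathcal G$ and $\varepsilon\tilde y_\varepsilon\to Y-(\eta,0)$.

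Let $k=\lfloor1/(N\varepsilon)\rfloor$. Precede the chains from $y_\varepsilon$ to $y'_\varepsilon$ by a link from $\tilde y_\varepsilon$, and follow them by a link to $\tilde y_\varepsilon+kw-\bar\ell$. Both links have duration about $\eta/\varepsilon$ and velocity $O(\eta)$. Thus
$$a(y_\varepsilon,y'_\varepsilon)\le e^{C\eta/\varepsilon}\,g(\tilde y_\varepsilon,\tilde y_\varepsilon+kw),$$
and $\limsup\varepsilon\ln a(y_\varepsilon,y'_\varepsilon)\le\Phi(P)+C\eta$. Letting $\eta\to0$, upper semicontinuity gives (i). Only countably many events were used.

**Step 4. The lower bound.** Let $Y\in\mathcal C$. Take a rational $P=w/N$ within $\eta^2$ of $Y-(\eta,0)$, and $k$ as above. By (5) and (7), $a(0,y_\varepsilon)\ge g(0,kw)e^{-C\eta/\varepsilon}$. Step 2 and the continuity of $\Phi$ in $\mathcal C$ give (ii). ∎

## 3 Growth along segments (The proof of Theorem 3)

By (1), $b(\Lambda_y)$ is the total $K^b$-weight of the chains that start from $b_0$ and end in $\Lambda_y$. By (H2) and (H3), for each compact $V'\subset V$ there is $C_1$ with the following property:

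> **(8)** For $n\ge C_1$ and $j\in nV'$, the links issued from any point of $\Lambda_y$, weighted by $K^b$, give a measure at least $e^{-C_1n}m$ on $\Lambda_{y+(n,j)}$.

We take for $V'$ a compact neighborhood of $v$.

**Step 1. One block.** Choose $w=N(1,v)\in\mathbb Z^{1+d}$ so large that (7) applies and $\mathbb E\ln g(0,w)\ge N(L(v)-\eta/4)$. Let $g_R$ be defined like $g$, keeping in $a$ only the chains with at most $R$ steps, all of size at most $R$. As $R\to\infty$, $g_R$ increases to $g$. By (H2), $g_R(0,w)$ is bounded below for large $R$. We can therefore fix $R\ge\ell$ such that $f=\ln g_R(0,w)$ is bounded and
$$\mathbb Ef\ge N(L(v)-\eta/2).$$

A *block* from $y$ is such a truncated chain from $\Lambda_y$ to $\Lambda_{y+w-\bar\ell}$, followed by an $\ell$-link to $\Lambda_{y+w}$. It has a bounded number of steps and stays within a fixed distance $R'$ of $y$. By (H3), $1-D_R\ge e^{-CD_R}$. Hence the blocks, weighted by $K^b$, send the measure $m$ on $\Lambda_y$ to a measure at least $e^{F(y)}m$ on $\Lambda_{y+w}$, where
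$$F(y)=f(\tau_y\omega)-C\sum_{|y'-y|\le R'}D_R(y').$$

**Step 2. Choosing a good line.** Let $B$ be the ball of radius $rs$ centered at $Y+\rho s(1,v)$; the constants $\rho$ and $r_0$ are fixed in Step 3. Set
$$k_\varepsilon=\Big\lfloor\frac{(1-2\rho)s}{N\varepsilon}\Big\rfloor,\qquad S(y)=\varepsilon\sum_{0\le k<k_\varepsilon}F(y+kw).$$
We average $S(y)$ over the lattice points with $\varepsilon y\in B$. A given point $y'$ can be written as $y+kw$ in $\varepsilon^{-1}\varphi(\varepsilon y')+O(1)$ ways, where
$$\varphi(X)=N^{-1}\big|\{\sigma\in[0,(1-2\rho)s]:X-\sigma(1,v)\in B\}\big|.$$
The function $\varphi$ is continuous, has compact support, and is at most $2rs$.

By (4), the average of the terms containing $f$ tends to $(1-2\rho)s\,\mathbb Ef/N$. For small $\varepsilon$, the disturbance terms involve only cells with $\varepsilon y'\in\mathcal T$. Their average is at most
$$C\,rs\Big(\frac\varepsilon{rs}\Big)^{1+d}\sum_{\varepsilon y'\in\mathcal T}D_R(y').$$
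So some $\tilde y_\varepsilon$, with $\varepsilon\tilde y_\varepsilon\in B$, satisfies
$$S(\tilde y_\varepsilon)\ge s\Big[(1-2\rho)\Big(L(v)-\frac\eta2\Big)-\frac C{r^d}\Big(\frac\varepsilon s\Big)^{1+d}\sum_{\varepsilon y\in\mathcal T}D_R(y)-o(1)\Big].$$

**Step 3. Conclusion.** Continue each chain ending in $\Lambda_{y_\varepsilon}$ by a link to $\tilde y_\varepsilon$, then by $k_\varepsilon$ blocks, then by a link to $y'_\varepsilon$. If $r_0/\rho$ is small enough, both links have velocity in $V'$ and duration at most $2\rho s/\varepsilon$. By (8) and the injectivity of gluing,
$$b(\Lambda_{y'_\varepsilon})\ge b(\Lambda_{y_\varepsilon})\exp\big\{(S(\tilde y_\varepsilon)-4C_1\rho s)/\varepsilon\big\}.$$
We fix $\rho$ so that $2\rho(|L(v)|+\eta+2C_1)\le\eta/2$, and then fix $r_0$. This proves (3). The null set comes from (4), applied to countably many functions $f$, and does not depend on $b$. ∎

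We now draw two consequences. Let
$$\mathcal O_\varepsilon=\{\varepsilon y:\ b(\Lambda_y)\ge\varepsilon^2\}.$$
Every sequence $\varepsilon\to0$ has a subsequence along which $\mathcal O_\varepsilon$ converges, in the sense of Kuratowski, to a closed set $\mathcal O\subset\{t\ge0\}$. This means that each point of $\mathcal O$ is a limit of points of $\mathcal O_\varepsilon$, and that each compact set disjoint from $\mathcal O$ is eventually disjoint from $\mathcal O_\varepsilon$. The set $\mathcal O$ plays the role of the zero set of the phase in [BM]. Its future
$$\mathcal O^+=\mathcal O+\big([0,\infty)\times\{0\}\big)$$
is also closed.

**Lemma 2.** *Assume (H1)–(H3), and let $\varepsilon y_\varepsilon\to Y$ along such a subsequence.*

*(i) Let $v\in V$ be rational and $\varepsilon y'_\varepsilon\to Y'=Y+s(1,v)$, with $s>0$. Suppose that the open segment $(Y,Y')$ avoids $\mathcal O^+$ and (H4) holds, or that it avoids $\mathcal O$ and (H4') holds. Then*
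$$\liminf\varepsilon\ln b(\Lambda_{y'_\varepsilon})\ge\liminf\varepsilon\ln b(\Lambda_{y_\varepsilon})+sL(v).$$

*(ii) Suppose $\max L>0$. There is $\delta_0>0$ with the following property. If $\liminf\varepsilon\ln b(\Lambda_{y_\varepsilon})\ge0$ and $Q$ is any cube centered at $Y$, then for small $\varepsilon$ we have $\overline M_\varepsilon(Q)>\delta_0$ under (H4), and $M_\varepsilon(Q)>\delta_0$ under (H4').*

**Proof.** (i) Fix $\eta>0$. For small $r$, the tube $\mathcal T$ is at positive distance from $\mathcal O^+$ in the first case, and from $\mathcal O$ in the second. Cover it by finitely many small cubes $Q$. Then $\overline M_\varepsilon(Q)=O(\varepsilon)$ in the first case, and $M_\varepsilon(Q)\le\varepsilon^2$ in the second. In both cases $D_{R,\varepsilon}(Q)\to0$, so the disturbance term in (3) tends to zero. Let $\eta\to0$.

(ii) Fix a rational $v\in V$ with $L(v)>0$. Apply Theorem 3 with $\eta=L(v)/3$, $r=r_0$ and $s=q/(2+|v|)$, where $q$ is the half-side of $Q$. Then $\mathcal T$ and $Y+s(1,v)$ lie in $Q$. The disturbance term in (3) is at most $C'D_{R,\varepsilon}(Q)$, with $C'$ independent of $Q$.

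Let $\delta_0$ be the constant of (H4) that guarantees $C'D_{R,\varepsilon}(Q)\le L(v)/3$. If $\overline M_\varepsilon(Q)\le\delta_0$ along a further subsequence, then (3) shows that $b(\Lambda_{y'_\varepsilon})$ is exponentially large. This contradicts $\overline M_\varepsilon(Q)\le\delta_0$. The argument under (H4') is identical. ∎

## 4 The spreading set (The proof of Theorem 1)

We take $\varepsilon=1/t$. Since $L$ is concave and $L(0)>0$, we have $0\in\operatorname{Int}W\subset V$, and $L>0$ on $\operatorname{Int}W$.

**Proof of Theorem 1, (i).** Let $x_0\in\operatorname{Int}W$. Choose $\mu<1$ with $x_0\in\operatorname{Int}(\mu W)$, and let $\psi$ be the gauge of $\mu W$. Then $\psi$ is Lipschitz and coercive, and $\psi(x_0)<1$. Consider any subsequence along which $\mathcal O_\varepsilon\to\mathcal O$.

**Step 1. The point $x_0$ is reached by time $\psi(x_0)$.** The set $\mathcal O$ contains the origin, because $b_0\ne0$. The test function
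$$\chi(t,x)=t+\psi(x_0-x)$$
therefore attains its minimum over $\mathcal O$ at some point $Y=(t_0,x_1)$, and $\chi(Y)\le\psi(x_0)$. As $\chi$ increases with $t$, we also have $\chi\ge\chi(Y)$ on $\mathcal O^+$.

Suppose $x_1\ne x_0$. Fix $\mu'\in(1,1/\mu)$ and let
$$\bar v=\mu'\,\frac{x_0-x_1}{\psi(x_0-x_1)}\in\operatorname{Int}W .$$
For small $\sigma>0$, we have $\chi(Y+\sigma(1,\bar v))=\chi(Y)-(\mu'-1)\sigma$. Since $\psi$ is Lipschitz, there are a rational $v\in\operatorname{Int}W$ and $s>0$ such that
$$\chi(Y+\sigma(1,v))<\chi(Y)\qquad\text{for }0<\sigma\le s .$$
This segment, including its endpoint $Y'=Y+s(1,v)$, avoids $\mathcal O^+$.

Since $Y\in\mathcal O$, there are cells with $\varepsilon y_\varepsilon\to Y$ and $b(\Lambda_{y_\varepsilon})\ge\varepsilon^2$. Lemma 2 (i) and $L(v)>0$ show that the births near $Y'$ are exponentially large. Thus $Y'\in\mathcal O$, a contradiction. Hence $x_1=x_0$ and $t_0\le\psi(x_0)$.

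**Step 2. Positive density.** Let $q>0$ satisfy $\psi(x_0)+3q<1$. Apply Lemma 2 (ii) to the cube of half-side $q$ centered at $(t_0,x_0)$. All the births counted in $\overline M_\varepsilon$ occur before time $1/\varepsilon$. So, for every open neighborhood $A'$ of $x_0+[-2q,2q]^d$,
$$\liminf\varepsilon^d\,\mathcal N_{1/\varepsilon}(A')\ge\delta_0(4q)^d .$$
The subsequence was arbitrary, so this holds as $\varepsilon\to0$.

By Vitali's covering theorem, an open set $A\subset W$ contains finitely many disjoint closed cubes of this kind with total volume arbitrarily close to $|A|$. Summing over them proves (i). ∎

**Proof of Theorem 1, (ii).** By (H5), $b(\Lambda_y)\le C\sum_{y_0}a(y_0,y)$, where the sum runs over the finitely many cells that contain founders. For $0\le s\le1$ and $x\in A$, superadditivity gives
$$\Phi(s,x)\le\Phi(1,x)-(1-s)L(0)\le L(x)<0 .$$
By Lemma 1 (i) and compactness, the cells with $\varepsilon y$ near a bounded part of $[0,1]\times A$ have uniformly exponentially small mass. There are only polynomially many of them. By (6), the cells with $\varepsilon|j|\ge2\lambda/\gamma$ and $\varepsilon n\le 1$ have exponentially small total mass. ∎

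## 5 Convergence to the Hamilton-Jacobi equation (The proof of Theorem 2)

Here $\Phi$ is continuous for $t>0$ and satisfies $\Phi\le\lambda t-\gamma|x|$. Hence the maximum in (2) is attained, and $U$ is finite and continuous for $t>0$. To prove (i), it suffices to show that
$$\varepsilon\ln b^\varepsilon(\Lambda_{y'_\varepsilon})\to u(t,x)\qquad\text{whenever }\varepsilon y'_\varepsilon\to(t,x),\ t>0 .$$
We may pass to subsequences, and we assume that $\mathcal O_\varepsilon\to\mathcal O$.

**Step 1. Upper bound.** The limit superior is nonpositive, since $b^\varepsilon(\Lambda_y)\le C$. By (H5),
$$b^\varepsilon(\Lambda_{y'_\varepsilon})\le\sum_j\beta^\varepsilon_j\,a((0,j),y'_\varepsilon),$$
where $\beta_j^\varepsilon\le C$ is the supremum of the density of $b_0^\varepsilon$ on $\Lambda_{(0,j)}$. By (6), the terms with $|\varepsilon j-x|$ larger than a suitable constant contribute at most $e^{U(t,x)/\varepsilon}$.

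There remain $O(\varepsilon^{-d})$ terms. Let $j_\varepsilon$ index the largest one, and assume that $\varepsilon j_\varepsilon\to\xi$. By Lemma 1 (i), this term has exponent at most $u_0(\xi)+\Phi(t,x-\xi)\le U(t,x)$.

**Step 2. Lower bound.** Let $\xi$ attain the maximum in (2), and put $\bar v=(x-\xi)/t$. Take $s\in(0,t)$ and a rational $v$ so close to $\bar v$ that
$$|x-\xi-sv|\le(|\bar v|+1)(t-s).$$
Let $Y_\sigma=(\sigma,\xi+\sigma v)$. We claim that some cells $y_\varepsilon$, with $\varepsilon y_\varepsilon\to Y_s$, satisfy
$$\liminf\varepsilon\ln b^\varepsilon(\Lambda_{y_\varepsilon})\ge\min\big(0,\ u_0(\xi)+sL(v)\big). \tag{9}$$

If $Y_\sigma\notin\mathcal O$ for all $\sigma\in(0,s]$, apply Lemma 2 (i), starting from the founders near $\xi$. Otherwise, let $\sigma_*$ be the largest $\sigma\le s$ with $Y_\sigma\in\mathcal O$. If $\sigma_*=s$, then (9) holds by the definition of $\mathcal O$. If $\sigma_*<s$, apply Lemma 2 (i), starting from $Y_{\sigma_*}$. This gives the lower bound
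$$(s-\sigma_*)L(v)\ge\min(0,sL(v)),$$
and (9) follows because $u_0\le0$.

By (8), a link from $y_\varepsilon$ to $y'_\varepsilon$ lowers the exponent by at most $C(t-s)$, where $C$ does not depend on $s$ or $v$. Letting $v\to\bar v$ and $s\to t$ proves (i).

**Step 3. Persistence.** By (i), the hypothesis of Lemma 2 (ii) holds at every point of $\{t>0,\ u=0\}$. Thus $\liminf M_\varepsilon(Q)\ge\delta_0$ for each cube centered in this set. The covering argument of Section 4 gives (ii). ∎

## 6 Qualitative properties

The Hamiltonian $H$ is the quantity used in applications.

**Proposition 1.** *Assume (H1), (H2). For $|p|<\gamma$, almost surely,*
$$H(p)=\lim_{n\to\infty}\frac1n\ln\sum_je^{p\cdot j}a(0,(n,j)). \tag{10}$$
*If $\max L>0$, the speed in the direction of a unit vector $e$ is*
$$\max_{v\in W}v\cdot e=\inf_{\kappa>0}\frac{H(\kappa e)}\kappa. \tag{11}$$

**Proof.** The lower bound in (10) follows from Lemma 1 (ii), since the supremum defining $H$ may be restricted to $V$. For the upper bound, (6) disposes of the terms with $|j|/n$ large, and Lemma 1 (i) controls the others. Formula (11) is Lagrange duality for the maximum of $v\cdot e$ under the concave constraint $L(v)\ge0$, with multiplier $1/\kappa$. Slater's condition holds because $\max L>0$. ∎

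In a homogeneous environment with one birth state, (10) is the growth rate of a scalar renewal equation. So $H(p)$ is the root $h$, when it exists, of the characteristic equation of [BMD],
$$\int e^{-h(t'-t)+p\cdot(x'-x)}K(z,dz')=1 .$$
For a matrix model whose environment varies only in time, (10) is the top Lyapunov exponent used in [SR]. For a periodic parabolic equation, it is the principal eigenvalue in the formula of [GF].

## 7 Examples

We first note a convenient criterion. Suppose that $D_R(y)$ is small whenever some *exposure* $X(y)\ge0$ is small, uniformly in $y$. Suppose also that the mean of $X$ over $\varepsilon y\in Q$ is at most $C\overline M_\varepsilon(Q)+o(1)$. Since $D_R\le1$, Markov's inequality gives (H4). With $M_\varepsilon$ in place of $\overline M_\varepsilon$, it gives (H4').

In the examples below, all coefficients are jointly stationary and ergodic.

**Example 1 (Admissible kernels).** Suppose that for every $r$ we have $K\ge c_rm$ on the steps with $a_1\le t'-t\le a_2$ and $|x'-x|\le r$. Here $a_2>a_1\ge1$ if $\mathbb T=\mathbb R$, after a choice of the time unit, and $a_1=a_2=1$ if $\mathbb T=\mathbb Z$. Then (H2) holds with $V=\mathbb R^d$. Indeed, subdivide the segment from $z$ to $z'$ regularly, and keep each term of the chain in a small fixed box around the corresponding subdivision point.

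Bounded dispersal is also allowed. Consider a homogeneous kernel with one birth state and a continuous density $k(a,\xi)$. Let $V$ be the convex hull of the velocities $\xi/a$ with $k(a,\xi)>0$, and assume $0\in V$. For a compact $V'\subset V$, choose finitely many balls on which $k$ is bounded below and whose centers generate a cone containing $\{1\}\times V'$ in its interior. A long displacement with velocity in $V'$ is a sum of such centers up to a bounded error. Spreading this error over the steps gives (H2). One fixed ball, on which $a\ge1$ after a choice of the time unit, supplies the first and last steps.

**Example 2 (Epidemics with random transmission).** Let $\mathbb T=\mathbb R$, and consider the spatial Kermack-McKendrick model
$$b=b_0+SF,\qquad\partial_tS=-SF,\qquad F(z')=\int A(z,z')b(z)\,dz,\qquad S(0,\cdot)=S_0 .$$
Assume that $S_0$ lies between two positive constants. Assume that $A\le Ce^{-2\gamma(t'-t+|x'-x|)}$, and that $A$ is bounded below as in Example 1. Then
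$$K=S_0(x')A(z,z')\,dz',\qquad K^b=e^{-\int_0^{t'}F(s,x')\,ds}\,K .$$
The cumulative births at each point are at most $S_0+C$. Hence the exposure
$$X(n,j)=\int_0^{n+1+R}\!\!\int e^{-2\gamma|x-j|}\,b(t,x)\,dx\,dt$$
is bounded, and $1-D_R\ge e^{-CX}$. Thus (H1)–(H5) hold, and Theorem 1 applies when $L(0)>0$.

The total number of births per unit volume stays bounded, so the conclusion of Theorem 2 (ii) fails here. Short memory is therefore needed in that theorem.

**Example 3 (Stage-structured models).** Let $\mathbb T=\mathbb Z$ and let $\Theta$ be finite. Take for $b$ the population at each census in the model of [NC, SR],
$$n_i(t+1,x')\,dx'=\sum_k\int P_{ik}\big(t,x,n(t,x)\big)\,n_k(t,x)\,J_{ik}(t,x;dx')\,dx .$$
We assume the following, uniformly in $(t,x,\omega)$.

- The nonzero entries of $P(t,x,0)$ form a fixed primitive pattern and lie between two positive constants.
- For these entries, the ratio $P_{ik}(t,x,n)/P_{ik}(t,x,0)$ is bounded below for bounded $n$ and tends to $1$ as $n\to0$. Moreover $P(t,x,n)\le P(t,x,0)$.
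- Each transition is either sedentary, $J_{ik}=\delta_x$, or has a density between a fixed positive continuous function of $x'-x$ and $Ce^{-2\gamma|x'-x|}$. At least one transition is of the second kind.
- Products of the sedentary parts of $P(t,x,0)$ decay geometrically.

By primitivity, any two stages can be joined through a dispersing transition in any sufficiently large number of steps. This gives (H2), as in Example 1. For a bounded solution, (H3) holds, and for some $\vartheta<1$,
$$|n(t,x)|\le C\vartheta^t+C\sum_{s<t}\vartheta^{t-s}\int e^{-2\gamma|x-x'|}\,|n(s,x')|\,dx' .$$
Taking for $X(y)$ the supremum of $|n|$ on $\Lambda_y$ gives (H4'). So the linear speed is the true speed for bounded solutions, including those with overcompensation.

**Example 4 (Reaction-diffusion models).** Let $\Theta=(0,1)$, and consider
$$\partial_tn=\operatorname{div}(A\nabla n)+B\cdot\nabla n+(r-h)\,n$$
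with no-flux boundary conditions in $\theta$. The derivatives are taken in $(x,\theta)$. The coefficients $A$, $B$, $r$ are bounded measurable functions of $(t,x,\theta)$, and $A$ is uniformly elliptic. The density dependence enters through a bounded mortality $h\ge0$.

Take $\mathbb T=\mathbb Z$ and $b=n$ at integer times. Let $K^b$ and $K$ be the fundamental solutions over one unit of time, with and without $h$. After reflection in $\theta$, the two-sided Gaussian bounds of [A] give (H1) and (H2). Also $e^{-\sup h}K\le K^b\le K$, which gives (H3) and (H5).

Duhamel's formula and the same bounds give, for any $s_0\in(0,\frac12)$,
$$D_R(k,j)\le2s_0\sup h+C_{R,s_0}\int_k^{k+1}\!\!\iint e^{-c|x-j|^2}\,h\,dx\,d\theta\,dt .$$
It therefore suffices to control the mean of $h$. We give two cases.

*(a) Competition.* Let $h=\int n\,d\theta$, or its convolution with a nonnegative integrable kernel, or $h=n$. For a bounded solution, the mean of $h$ over $Q/\varepsilon$ is at most $CM_\varepsilon(Q)+o(1)$, so (H4') holds. This covers the model of [BM] with random microscopic coefficients and trait-dependent motility. It also covers scalar KPP equations with a diffusion matrix that is random in space and time, without any assumption on correlations.

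*(b) A diffusing resource.* Let nothing depend on $\theta$, and let
$$h=\beta(1-S),\qquad\partial_tS=d_S\Delta S-\beta Sn,\qquad S(0,\cdot)=1,$$
with $\beta\ge0$ bounded. This is the SIR system with mobile susceptibles; the periodic case with immobile susceptibles was treated in [DG]. For a smooth cut-off $\varphi(\varepsilon x)\ge0$,
$$\frac d{dt}\int(1-S)\,\varphi(\varepsilon x)\,dx\le C\varepsilon^{2-d}+C\int n\,\varphi(\varepsilon x)\,dx .$$
Integrate over a time of order $1/\varepsilon$, and use the Gaussian bound to control $n$ between integer times. The mean of $h$ over $Q/\varepsilon$ is then at most $C\overline M_\varepsilon(Q)+o(1)$. So (H4) holds, and Theorem 1 applies when $L(0)>0$. No uniform bound on $n$ is needed, and the spreading set does not depend on $d_S$.
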